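\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sym}{sym}

\title[Navier--Stokes with transport noise in Sobolev spaces]{Global non-unique solutions with explicit Sobolev regularity for the 3D Navier--Stokes equations with transport noise}
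\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Navier--Stokes equations, transport noise, convex integration}

\begin{document}

\begin{abstract}
Fix $\alpha<11/4$. For every divergence-free, square integrable initial datum we construct infinitely many global, probabilistically strong solutions of the three-dimensional Navier--Stokes equations with Stratonovich transport noise which, at positive times, are continuous in $W^{s,p}$ whenever $(1+s)p\le\alpha$. This covers $H^s$ for $s<3/8$, $L^p$ for $p<11/4$ and $W^{1,p}$ for $p<11/8$. The scaling-critical value of $\alpha$ is $3$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the system
\begin{equation}\label{eq:strat}
du+(u\cdot\nabla)u\,dt+\sum_{k\in I}(\sigma_k\cdot\nabla)u\circ dB^k+\nabla p\,dt=\Delta u\,dt,\qquad \dvg u=0,
\end{equation}
on $\T^3=\R^3/\Z^3$; other periods are obtained by scaling. The set $I$ is finite, the fields $\sigma_k$ are smooth and divergence free, and the $B^k$ are independent Brownian motions on a stochastic basis $(\Omega,\mathcal F,(\mathcal F_t),\mathbb P)$ with the usual conditions. Let $\cP$ be the projector onto mean-free, divergence-free fields, and let $L_k=\cP(\sigma_k\cdot\nabla)$. The It\^o form of \eqref{eq:strat} is
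\begin{equation}\label{eq:NS}
du=\Big(\Delta u+\frac12\sum_kL_k^2u-\cP\dvg(u\otimes u)\Big)dt-\sum_kL_ku\,dB^k .
\end{equation}
By a \emph{probabilistically strong, analytically weak solution} we mean a divergence-free process, progressively measurable on the given basis and with paths in $L^2_{loc}L^2_x\cap C_tH^{-1}_x$, that satisfies the integrated form of \eqref{eq:NS} in the sense of distributions.

Pappalettera \cite[Theorem 1.1]{Pa} proved that every divergence-free $u_0\in L^2_x$ gives rise to infinitely many such solutions in $L^{p}_{loc}L^2_x\cap L^2_{loc}W^{1,1}_x\cap C_tH^{-1}_x$, $p<4$. When the datum is not prescribed, he also obtained solutions with given energy in $C_t(H^\gamma_x\cap W^{1+\gamma,1}_x)$ for some small $\gamma>0$ \cite[Theorem 1.2]{Pa}. We improve the first result as follows.

\begin{thm}\label{thm:main}
Let $\alpha<11/4$ and $\bar p<\infty$, and let $u_0$ be $\mathcal F_0$-measurable, divergence free and in $L^2_x$ almost surely. There are infinitely many probabilistically strong, analytically weak solutions of \eqref{eq:NS} with $u(0)=u_0$ and with pairwise different laws, such that almost surely
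\[
u\in L^{\bar p}_{loc}([0,\infty),L^2_x)\cap L^2_{loc}([0,\infty),W^{1,1}_x)\cap C([0,\infty),H^{-1}_x)
\]
and
\begin{equation}\label{eq:reg}
u\in C((0,\infty),W^{s,p}_x)\quad\text{for all } s\ge0,\ p\ge1\text{ with }(1+s)p\le\alpha .
\end{equation}
\end{thm}

For smooth data the initial time need not be excluded.

\begin{thm}\label{thm:smooth}
If moreover $u_0$ is smooth, for instance $u_0=0$, then the solutions can be chosen so that \eqref{eq:reg} holds on $[0,\infty)$.
\end{thm}

Thus the regularity $H^\gamma_x\cap W^{1+\gamma,1}_x$ is available for every $\gamma<3/8$, from every datum and at all positive times.

Non-uniqueness of finite energy weak solutions goes back to Buckmaster and Vicol \cite{BV}, in $C_tH^\gamma_x$ with $\gamma$ small. Arbitrary $L^2$ data were treated, with additive noise, in \cite{HZZ}, and with continuous energy in \cite{CZZ}. Convex integration for transport noise originates in \cite{HLP}. Already for $\sigma_k=0$, the best time-uniform integrability of the gradient that we have found for solutions of this kind is due to Nguyen and Wang \cite{NW}. They obtain $C_tW^{1,p}_x$ with $p=6/5+5\cdot10^{-5}$, hence $C_tL^q_x$ with $q=2+5/35999$, for a dense set of data. We reach every $p<11/8$ and $q<11/4$. Instability methods give deterministic non-uniqueness in almost critical spaces \cite{CIJP}, but for special singular data.

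Our approximate solutions solve \eqref{eq:NS} exactly, except that they jump at certain times. One step replaces a jump at scale $\ell$ by jumps at smaller scales in a time window of length $\ell^2$, and rejoins the old solution at the end of the window. A jump is measured by an $l^\gamma$ sum of local norms with $\gamma<1$, which in effect counts the cubes it occupies. Its small parts are concentrated near points. Its large parts are cancelled by thin decaying tubes. These are inserted in a finely mixed state, which requires only a small stress, and are then unmixed. Both operations are staggered in time. No flow transformation is used.

Several ingredients are borrowed. The tubes are viscous versions of the Mikado flows of \cite{DaSz}, and decaying flows of this type generate coarser ones in \cite{CP}. Exact solutions on subintervals and concentration of errors in time appear in \cite{BCV,CL}. Close consecutive scales, tracking of supports and correctors of high order are features of \cite{NV}. Steering low modes by high ones is the method of \cite{AS}, and alternating control with dissipation on shrinking intervals is that of \cite{LR}. Gradient growth by alternating shears is as in \cite{DEIJ}.

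The natural conjecture is that the theorems hold for all $\alpha<3$. This would be optimal, because for $\sigma_k=0$ weak solutions in $C_tL^3_x$ are unique \cite{FLT}, \cite[Theorem 1.3]{CL}. We do not prove it. Our method needs $\alpha<5-3\gamma$, and the $|x|^{-4}$ tail of the kernel of $\cP\dvg$ belongs to $l^\gamma$ only if $\gamma>3/4$. We also do not prescribe the energy, and our solutions are not claimed to be Leray--Hopf.

\section{Preliminaries}

\subsection{Parameters and conventions}
We may assume $2<\alpha<11/4$. Fix $\gamma\in(3/4,1)$ and $\kappa,c,\omega$ with
\[
3\gamma-2<\kappa<3-\alpha,\qquad 0<c<4-3/\gamma,\qquad 6/\gamma-3<\omega<5-2c .
\]
Let $\eps>0$ be small depending on these numbers and on $\bar p$, and put $N=\lceil\eps^{-4}\rceil$ and $\delta=\eps^{10}$. Given a small $\ell\in2^{-\N}$, let $r,h,\nu,\mu,\eta,\beta$ be the powers of $2$ nearest to
\[
\ell^{\eps},\quad \ell^{\eps^2},\quad \ell^{\eps^3},\quad \ell^{\eps^7},\quad \ell^{\eps^8},\quad \ell^{\eps^9},
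\]
in this order, and set
\[
d=hr^2,\qquad \lambda=h^3r^2,\qquad m_*=\mu^{N+10}\gtrsim\ell^{2\eps^3}.
\]

Constants implicit in $\lesssim$ do not depend on $\ell$. A constant $C$ in an exponent does not depend on $\eps$ either. We write $X\la Y$ if $X\lesssim\ell^{-\varsigma}Y$ for every $\varsigma>0$. For random quantities this is required outside an event of probability $O(\ell^n)$ for every $n$, conditionally on the initial time of the window under consideration. Polynomially many such statements can therefore be used at once. A field $f$ is \emph{negligible} if $\lambda^i|\nabla^if|\lesssim\ell^{200}$ for $i\le N+2$.

A \emph{stress} is a field of symmetric matrices, and $a\odot b=\frac12(a\otimes b+b\otimes a)$. We denote by $\mathcal R$ the symmetric inverse divergence of \cite{DLS}, a Fourier multiplier of order $-1$.

\subsection{Rescaling and local norms}
Working \emph{at scale $\ell$} from a time $t_0$ means replacing a velocity $u$, a stress $R$, and $\sigma_k$, $B^k$ by
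\[
\ell u(t_0+\ell^2t,\ell x),\qquad R(t_0+\ell^2t,\ell x),\qquad\sigma_k(\ell x),\qquad \ell^{-1}(B^k_{t_0+\ell^2t}-B^k_{t_0}).
\]
This preserves \eqref{eq:NS} and the relation $u=\cP\dvg R$, now on $\R^3/\ell^{-1}\Z^3$. A stress acting as a $dt$ forcing acquires a factor $\ell^2$.

Let $\chi_j=\chi(\cdot-j)$, $j\in\Z^3/\ell^{-1}\Z^3$, where $\chi\in C^\infty_c((-1,1)^3)$ and $\sum\chi_j^2=1$. Define
\[
|f|_{s,j}=\|\chi_jf\|_{H^s},\qquad \|f\|_{s,q}=\big\|(|f|_{s,j})_j\big\|_{l^q},\qquad 0<q\le\infty .
\]
Let $s\ge4$ and pass from scale $\ell$ to a scale $\ell'\le\ell$. By Sobolev embedding, each new local norm of a stress is bounded by a constant times the neighbouring old ones. For a velocity one gains in addition a factor $\ell'/\ell$.

Put $K_{ij}=\langle i-j\rangle^{c-4}$, with the periodic distance. Then $K$ is bounded on $l^q$ for $q\ge\gamma$, and $(K^2)_{ij}\lesssim K_{ij}$. The kernel of $\cP\dvg$ decays like $|x|^{-4}$. That of a fixed pseudodifferential operator $T$ of order zero on $\T^3$ decays like $|x-y|^{-3}$, and $\ell\langle i-j\rangle^{-3}\lesssim\ell^cK_{ij}$. Hence, at scale $\ell$ and for integers $s$,
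\begin{equation}\label{eq:kernel}
|\cP\dvg f|_{s-1,i}\lesssim\sum_jK_{ij}|f|_{s,j},\qquad |\ell Tf|_{s,i}\lesssim\ell^c\sum_jK_{ij}|f|_{s,j}.
\end{equation}

\subsection{A linear estimate}
At scale $\ell$, let $\cN_k=\sigma_k\cdot\nabla+\ell T_k$ with $T_k$ as in \eqref{eq:kernel}, and let $\mathcal L=\Delta+\frac12\sum\cN_k^2$. Consider
\begin{equation}\label{eq:lin}
dY=(\mathcal LY+\cA Y+F)\,dt-\sum_k(\cN_kY+G_k)\,dB^k,\qquad 0\le t\le1,
\end{equation}
where $F$, $G_k$ and the linear operator $\cA(t)$ are progressively measurable and
\begin{equation}\label{eq:A}
|\cA Y|_{s-1,i}\lesssim\sum_jK_{ij}|Y|_{s,j}.
\end{equation}

\begin{lem}\label{lem:lin}
Let $s$ be an integer and
\[
m_j(t)=|Y(0)|_{s,j}+\Big(\int_0^t|F|_{s-1,j}^2+\sum_k|G_k|^2_{s,j}\,dt'\Big)^{1/2}+\ell^{100}.
\]
Uniformly in $j$ and in all $t$ with $\sup_im_i(t)\le1$, and for $q\in\{\gamma,1,\infty\}$,
\begin{equation}\label{eq:linest}
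|Y(t)|^2_{s,j}\la\sum_i\langle i-j\rangle^{-\omega}m_i(t)^2,\qquad \|Y(t)\|_{s,q}\la\|m(t)\|_{l^q}.
\end{equation}
If $F=G_k=0$ and \eqref{eq:A} holds for $-3\le s\le N$, then $\|Y(t)\|_{N,q}\la\|Y(0)\|_{-3,q}$ for $t\ge1/2$.
\end{lem}

\begin{proof}
Fix $j$ and let $\varrho_i=\langle i-j\rangle^{\pm\omega}$. We first check that $K$ is bounded on $l^2(\varrho)$. By duality it suffices to treat the plus sign, and we take $j=0$. Where $\langle i\rangle\le2\langle i'\rangle$, the matrix $\varrho_i^{1/2}K_{ii'}\varrho_{i'}^{-1/2}$ is dominated by $K$. Elsewhere it is dominated by $\langle i\rangle^{\omega/2+c-4}\langle i'\rangle^{-\omega/2}$, which is Hilbert--Schmidt because $3<\omega<5-2c$.

Consider the Hilbert norm $[Y]_s^2=\sum_i\varrho_i|Y|_{s,i}^2$. The operator $\sigma_k\cdot\nabla$ is skew-symmetric in $H^s$ up to order zero, and its commutator with $\chi_i$ is a multiplication. With \eqref{eq:kernel}, it follows that $\cN_k+\cN_k^*$ is bounded for $[\cdot]_s$. Therefore
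\[
|(Y,\cN_kY)|\lesssim[Y]_s^2,\qquad (Y,\cN_k^2Y)+[\cN_kY]_s^2=((\cN_k+\cN_k^*)Y,\cN_kY)\lesssim[Y]_s[Y]_{s+1}.
\]
Also $(Y,\cA Y)\lesssim[Y]_s[Y]_{s+1}$. The Laplacian absorbs these terms. It\^o's formula, the Burkholder--Davis--Gundy inequality and Gronwall's lemma give, for every $n$,
\begin{equation}\label{eq:energy}
\mathbb E\Big(\sup_t[Y]_s^2+\int_0^1[Y]_{s+1}^2\Big)^n\lesssim\mathbb E\Big([Y(0)]_s^2+\int_0^1[F]_{s-1}^2+\sum_k[G_k]_s^2\Big)^n .
\end{equation}
Switch off the forcing when the quantity in brackets on the right reaches a dyadic level, and apply Chebyshev's inequality. A union bound over the $O(\log\ell^{-1})$ relevant levels gives $[Y(t)]_s^2\la\sum_i\varrho_im_i(t)^2$. With the minus sign this is the first bound in \eqref{eq:linest}, and it implies the case $q=\infty$.

For $q\le1$ write $Y=\sum_jY_j$, where $Y_j$ has data $\chi_j^2Y(0)$, $\chi_j^2F$, $\chi_j^2G_k$. The plus sign gives $[Y_j(t)]_s\la m_j(t)$. Since $\omega q/(2-q)>3$, H\"older's inequality yields $\|Y_j\|_{s,q}\lesssim[Y_j]_s$. Now sum the $q$-th powers.

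For the last claim, apply It\^o's formula successively to $t^i[Y]^2_{i-3}$ for $i=1,\dots,N+3$. The extra term $it^{i-1}[Y]_{i-3}^2$ is controlled by the dissipation at the previous step. Then argue as above.
\end{proof}

The same inequalities make \eqref{eq:lin} coercive in the triple $H^{s+1}\subset H^s\subset H^{s-1}$, so it is well posed \cite[Chapter 4]{LiRo}. Truncation and a fixed point argument then give a unique local solution of \eqref{eq:NS} that is continuous in $H^{N-1}$ and exists as long as this norm stays bounded. We call it a \emph{regular solution}. One may also add a non-anticipating drift that is Lipschitz on bounded sets from $C_tH^{N-1}$ to $L^\infty_tH^{N-2}$.

We use Lemma \ref{lem:lin} in two ways.

\emph{Velocities.} A regular solution $u$ solves \eqref{eq:lin} with $T_k=[\cP,\sigma_k\cdot\nabla]$ and $\cA Y=-\cP\dvg(u\otimes Y)$. Here \eqref{eq:A} holds for $s=N-1$ while $\|u\|_{N-1,\infty}\le1$.

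\emph{Stresses.} Let $T_k=\mathcal R[\sigma_k\cdot\nabla,\cP\dvg]$, which has order zero. Then $L_k\cP\dvg=\cP\dvg\cN_k$. Suppose that $u$ and $\bar u$ solve \eqref{eq:NS} with additional forcings whose difference is $\cP\dvg F\,dt-\sum\cP\dvg G_k\,dB^k$. If $u-\bar u=\cP\dvg Y$ initially, then by linear uniqueness
\begin{equation}\label{eq:diff}
u-\bar u=\cP\dvg Y,\quad\text{where $Y$ solves \eqref{eq:lin} with }\cA Y=-(u+\bar u)\odot\cP\dvg Y .
\end{equation}
Here \eqref{eq:A} holds for $-3\le s\le N$ while $\|u\|_{N-1,\infty},\|\bar u\|_{N-1,\infty}\le1$.

In both cases we stop when one of these norms reaches $1$. In every application the resulting bound is $\la$ a positive power of $\ell$, so the stopping does not occur outside the exceptional event. We will not repeat this bootstrap.

\subsection{Unmixed tubes}
For $\tau\ge0$ put $\rho=\min\{1,(\tau+d^2)^{1/2}\}$ and $\bar\rho=\min\{1,(\tau+r^2)^{1/2}\}$. The first lemma gives a scalar that oscillates initially at wavelength $d$ but decays as slowly as if its wavelength were $r$.

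\begin{lem}\label{lem:unmix}
There are smooth functions $g(y)$ and $\cG(\tau,y)$, $y\in\T^2$, supported in $|y|\lesssim r$, with $\int g=0$, with $\cG=0$ for $\tau=0$ and for $\tau\ge r^2$, and with
\[
|\nabla^jg|\la r^{-2}d^{2-j},\qquad|\partial_\tau^i\nabla^j\cG|\la\rho^{2-2i-j},
\]
such that the following holds. If $V=(\partial_2\Delta\cG,-\partial_1\Delta\cG)$ and
\[
\partial_\tau\vartheta+V\cdot\nabla\vartheta=\Delta\vartheta,\qquad\vartheta(0)=\Delta g,
\]
then $\int_0^\infty\|\vartheta\|_{L^2}^2\,d\tau=1$.
\end{lem}

\begin{proof}
Let $k=\lceil(\log\ell^{-1})^{1/2}\rceil$, $A=(r/d)^{1/k}$ and $d_n=rA^{-n}$. Then $A\to\infty$ as $\ell\to0$, while $A\la1$ and $C^k\la1$ for every constant $C$. Let $\phi_0=\phi(\cdot/r)$ with $\phi\ne0$ smooth, mean free and supported in the unit disc. For $1\le n\le k$ define
\[
\phi_n(y)=\phi_{n-1}\big(y+d_{n-1}\sin(y_i/d_n+\alpha_n)e_{i'}\big),\qquad\{i,i'\}=\{1,2\}.
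\]
Choose $i'$ and $\alpha_n\in\{0,\pi/2\}$ so that $\|\cos(y_i/d_n+\alpha_n)\partial_{i'}\phi_{n-1}\|_{L^2}\ge\frac12\|\nabla\phi_{n-1}\|_{L^2}$. The shear preserves $y_i$ and the measure, so $\|\nabla\phi_n\|_{L^2}\ge(A/2-1)\|\nabla\phi_{n-1}\|_{L^2}$. Hence $\|\nabla\phi_k\|_{L^2}\gtrsim4^{-k}r/d$. The chain rule gives $|\nabla^j\phi_n|\le C_j^{n+1}d_n^{-j}$, also for intermediate amounts of shear. All these functions are supported in $|y|\le3r$.

We undo the shears in the order $n=k,\dots,1$ on consecutive time intervals of lengths $C_*^{-k}d_n^2$, where $C_*$ is a large constant. On the $n$-th interval take
\[
\cG=\pm\psi_n'(\tau)\,d_{n-1}d_n^3\cos(y_i/d_n+\alpha_n)\,\zeta(y/r).
\]
Here $\psi_n$ is a rescaled smooth transition from $0$ to $1$, and $\zeta$ is a cutoff equal to $1$ on $|y|\le4$. On this interval $d_n\la\rho\lesssim d_n$, which gives the bounds on $\cG$. For the right signs, the solution $\bar\vartheta$ of $\partial_\tau\bar\vartheta+V\cdot\nabla\bar\vartheta=0$ with $\bar\vartheta(0)=\phi_k$ equals $\phi_0$ after the last interval.

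Take first $g=-d^2\phi_k$. Then $(\vartheta,\bar\vartheta)(0)=d^2\|\nabla\phi_k\|^2_{L^2}\gtrsim16^{-k}r^2$ and $\|\vartheta(\tau)\|_{L^2}\le C^kr$. Since $\frac{d}{d\tau}(\vartheta,\bar\vartheta)=(\vartheta,\Delta\bar\vartheta)$, the pairing changes by at most $C^{2k}C_*^{-k}r^2$ during the $k$ intervals and a further interval of length $C_*^{-k}r^2$, with $C$ independent of $C_*$. For $C_*$ large we get $\|\vartheta\|_{L^2}\gtrsim16^{-k}r$ on this further interval. So $r^4\la\int\|\vartheta\|^2_{L^2}<\infty$, and we normalise by a factor $\la r^{-2}$.
\end{proof}

The next lemma, stated at scale $\ell$, provides the building blocks. Put $\nu_i=\nu^{-(i-N+3)_+}$.

\begin{lem}\label{lem:tube}
Let $|\xi|=1$ and $a\in C_c^\infty((-1,1)^3)$, and let $b(t,x)$ be a vector field, continuous in $t\ge0$, with $|\nabla^ia|+|\nabla^ib|\lesssim\nu_i$ for all $i$. There are stresses $\Sigma,M,Q$ supported in $[0,h]\times(-2,2)^3$, and a stress $Q_0$, such that $w=\cP\dvg\Sigma$ satisfies, up to negligible errors,
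\begin{equation}\label{eq:tube}
\partial_tw-\Delta w+\cP\dvg(w\otimes w+2b\odot w)=\cP\dvg(M+Q),\qquad w(0)=\cP\dvg Q_0 .
\end{equation}
Moreover, for $i\le N+2$:
\begin{enumerate}
\item[(i)] $M=f(t)a^2\xi\otimes\xi+M'$, where $f\ge0$, $\int f=1$ and $\int\|M'\|_{C^{N+1}}dt\lesssim h^{1/2}$.
\item[(ii)] $Q_0$ and $Q$ are supported in $O(h^{-2})$ fixed cylinders of radius $O(hr)$ and length $O(1)$, $Q=0$ for $t\ge h^2r^2$, and
\[
\lambda^i|\nabla^iQ_0|\la h,\qquad\lambda^i|\nabla^iQ|\la(t+\lambda^2h^{-2})^{-1}.
\]
\item[(iii)] $\lambda^i|\nabla^i\Sigma|\la\lambda^{-1}$ and $\lambda^i|\nabla^iw|\la h\lambda^{-1}$, and $w$ is negligible outside $(-2,2)^3$.
\item[(iv)] $\Sigma$ is $C^1$ in time. All objects at time $t$ are continuous polynomial functionals of $b|_{[0,t]}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose coordinates with $\xi=e_3$ and write $x_\perp=(x_1,x_2)$. We work with functions of $(\tau,x,y)$, $y\in\T^2$, and set $\tau=t/h^2$, $y=x_\perp/h$ at the end. Thus $\partial_t=h^{-2}\partial_\tau$, and the gradient becomes $D=\nabla_x+h^{-1}\nabla_y$. We have $h^2D^2=\Delta_y+E$ with $E=2h\nabla_\perp\cdot\nabla_y+h^2\Delta_x$. Let $\langle f\rangle_y$ be the mean in $y$ and $f^\circ=f-\langle f\rangle_y$.

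\emph{Step 1: a class of profiles.} Write $f\in\sS$ if for all $i,j$, uniformly in $\tau$ and $x$,
\[
\|\nabla_x^i\nabla_y^jf\|_{L^1_y}+\bar\rho^2\|\nabla_x^i\nabla_y^jf\|_{L^\infty_y}\la\nu_i\rho^{-j}e^{-\tau}.
\]
An $x$-derivative costs at most $\nu^{-1}$, and a $y$-derivative costs $\rho^{-1}$. Multiplication by $b$, by $V$, or by an element of $\sS$ costs respectively $1$, $\rho^{-1}$, or $\bar\rho^{-2}$. We need three further facts.

(A) The operators $\nabla_y^i\Delta_y^{-1}$, $i\le2$, preserve $\sS$. Indeed, use their boundedness on $L^q_y$ with $q$ close to $1$ or to $\infty$, and interpolate with the derivative bounds. The loss is an arbitrarily small power of $\ell$.

(B) If $\langle v\rangle_y=0$ and $\nabla_yv\in\sS$, then $v\in\sS$ and multiplication by $v$ costs $\bar\rho^{-1}$. This follows from Poincar\'e's inequality and from $\|v\|_{L^\infty}^2\lesssim\|\nabla v\|_{L^1}\|\nabla v\|_{L^\infty}$.

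(C) Let $(\partial_\tau-\Delta_y+V\cdot\nabla_y)f=F$, or the same equation without $V$. If $F\in\rho^{-2}\sS$, if $f(0)$ obeys the bounds of $\sS$, and if both have zero mean, then $f\in\sS$.

To prove (C), note that $x$-derivatives commute with the equation. Since the propagator contracts $L^1$ and $L^\infty$, and $\int_0^1\rho^{-2}d\tau\la1$, we get the $L^1$ bound for $\tau\le1$ and the $L^\infty$ bound for $\tau\le2r^2$. For larger $\tau$ we have $V=0$ on $[\tau/2,\tau]$, and the heat kernel gives the $L^\infty$ bound. For $\tau\ge1$ the spectral gap gives the decay. To bound $\nabla_y^jf$ by induction on $j$, use Duhamel's formula for the heat equation on an interval of length $\ell^{2\varsigma}\rho^2$ ending at $\tau$, or on $[0,\tau]$ if that is shorter. Put one derivative on the heat kernel. The term containing $V\nabla_y^jf$ has a factor $\ell^\varsigma\rho\|V\|_{L^\infty}\ll1$ and is absorbed.

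\emph{Step 2: the expansion.} We look for $W=h^{-1}\theta\xi+v$ with $v\perp\xi$, where $\theta,v,\pi$ have zero mean in $y$ and
\begin{equation}\label{eq:W}
\begin{gathered}
\partial_tW-D^2W+D\cdot S^\circ+h^{-1}D\pi=0,\qquad D\cdot W=0,\\
S=W\otimes W+2b\odot W+2h^{-2}\theta\,V\odot\xi .
\end{gathered}
\end{equation}
In components this reads
\begin{align*}
(\partial_\tau-\Delta_y+V\cdot\nabla_y)\theta&=hF_1,\\
(\partial_\tau-\Delta_y)v+\nabla_y\pi&=-\partial_3(\theta V)^\circ+hF_2,\\
\dvg_yv&=-\partial_3\theta-h\dvg_\perp v,
\end{align*}
where, with $\Xi=\theta v+\theta b_\perp+hb_3v$,
\begin{align*}
F_1&=\big[h^{-1}E\theta-\dvg_y\Xi-\dvg_\perp(\theta V+h\Xi)-\partial_3(\theta^2+2hb_3\theta+h\pi)\big]^\circ,\\
F_2&=\big[h^{-1}Ev-\nabla_\perp\pi-(\dvg_y+h\dvg_\perp)(v\otimes v+2b_\perp\odot v)-\partial_3\Xi\big]^\circ .
\end{align*}
As initial datum we take the divergence-free field $D^2(hag)\xi-D\partial_3(hag)$, that is,
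\[
\theta(0)=a\Delta_yg+2h\nabla_\perp a\cdot\nabla_yg+h^2g\Delta_\perp a,\qquad v(0)=-\partial_3a\,\nabla_yg-hg\nabla_\perp\partial_3a .
\]
It equals $\cP\dvg Q_0$ for $Q_0=2\sym D(hag\xi)$. This $Q_0$ satisfies (ii), because $r^{-2}d=h$.

Insert series $\sum_nh^n(\theta_n,v_n,\pi_n)$ and compare the explicit powers of $h$, regarding $a,b,g,V$ as given. Then $\theta_0=a\vartheta$. We claim that, up to a factor $\nu^{-C(n+1)}$,
\begin{equation}\label{eq:profiles}
\theta_n\in\sS,\qquad\nabla_yv_n\in\sS,\qquad\nabla_y^2\pi_n\in\rho^{-2}\sS .
\end{equation}
Assume this below order $n$. By Step 1, the coefficients of $h^n$ in $hF_1$, $hF_2$ and $h\nabla_yF_2$ lie in $\rho^{-2}\sS$. Then (C) gives $\theta_n$, and so $\nabla_y(\theta_nV)\in\rho^{-2}\sS$. Applying (C) to $\curl_yv_n$, and using the third equation and (A), we get $v_n$. By the equations for $\theta_n$ and $v_{n-1}$ we have $(\partial_\tau-\Delta_y)\dvg_yv_n\in\rho^{-2}\sS$. The divergence of the second equation and (A) then give $\pi_n$. Each order uses a bounded number of $x$-derivatives, which proves the claim.

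Since $\nu^{-C}\le h^{-1/2}$, we can truncate the series at an order $n_0=n_0(\eps)$ so that \eqref{eq:W} holds up to $O(\ell^{300})$. We also cut off smoothly on $1/(2h)\le\tau\le1/h$, at an exponentially small cost. From now on $W$ denotes the truncated field. It is supported in $\operatorname{supp}a$. Every $D$-derivative costs at most $(hd)^{-1}\le\lambda^{-1}$.

\emph{Step 3: conclusion.} Let $\tilde\chi\in C_c^\infty((-2,2)^3)$ equal $1$ near $[-1,1]^3$. Put
\[
\Psi=D\times(h^2\tilde\chi\cG\xi),\qquad U=D^2\Psi,\qquad W'=h^2\sum_{n\le n_0}(-\Delta_y^{-1}E)^n\Delta_y^{-1}W,
\]
and $\Sigma=2\sym D(W'+\Psi)$. Then $U=h^{-1}V$ on the support of $W$, and $U(0)=0$. The difference $D^2W'-W$ and its time derivative are $O(\ell^{300})$, after enlarging $n_0$ if necessary. Hence $w=W+U$ up to a negligible error, and \eqref{eq:tube} holds with
\[
M=\langle S\rangle_y,\qquad Q=2(\partial_t-D^2)\sym D\Psi+U\otimes U+2U\odot(v+b).
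\]
On the support of $\cG$ we have $|D\Psi|\la1$, $|U|\la(h\rho)^{-1}$ and $|v|+|b|\la(h\rho)^{-1}$. So $|Q|\la(h\rho)^{-2}$, which is (ii). The bounds $|W|\la h^{-1}r^{-2}$ and $|U|\la(hd)^{-1}=h\lambda^{-1}$, together with (A), give (iii).

The leading part of $M$ is $h^{-2}a^2\|\vartheta\|^2_{L^2}\xi\otimes\xi$. Its integral in $t$ is $a^2\xi\otimes\xi$, up to the exponentially small cutoff error. By \eqref{eq:profiles}, the remaining terms have integrated $C^{N+1}$ norm
\[
\la\nu^{-C}\Big(h\int_0^\infty\bar\rho^{-2}e^{-\tau}d\tau+\int_0^{r^2}\rho^{-1}d\tau\Big)\la\nu^{-C}h .
\]
This proves (i). Property (iv) holds by construction.
\end{proof}

\section{Construction of solutions}

\subsection{Iterative assumptions and main proposition}
A \emph{jump at scale $\ell$} at a time $t_0$ is an $\mathcal F_{t_0}$-measurable pair $(v,R)$, where $v$ is divergence free and $R$ is a stress. It describes the passage from the state $v+\cP\dvg R$ to the state $v$. Its \emph{window} is $[t_0,t_0+\ell^2)$, and we denote by $\bar u$ the regular solution with $\bar u(t_0)=v$. The jump is \emph{admissible} if, at scale $\ell$,
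\begin{equation}\label{eq:adm}
\|v\|_{N-1,\infty}\le\ell^\delta,\qquad\|R\|_{N,\infty}\le\ell^\delta .
\end{equation}
For $q\in\{\gamma,1\}$ we set
\[
n_q=\|R\|_{N,q}^q,\qquad\Pi_q=\ell^{\kappa_q}n_q,\qquad\text{where }\kappa_\gamma=\kappa,\quad\kappa_1=1+10\eps .
\]
Note that $n_1\le n_\gamma\lesssim\ell^{-3}$ for an admissible jump.

\begin{prop}\label{prop:it}
Let $\ell$ be small enough. The window has a deterministic finite partition into one \emph{waiting interval} and windows of scales $\ell'\in\{\lambda\ell,\mu\ell,\beta\ell\}$. Its first and last pieces are windows. For every admissible jump there are an adapted process $u'$ and a stopping time $\mathfrak f$, with $\mathbb P(\mathfrak f\le t_0+\ell^2\mid\mathcal F_{t_0})\le\ell^{10}$, such that the following holds before $\mathfrak f$.
\begin{enumerate}
\item[(a)] On each piece $u'$ is a regular solution, and $u'$ and $\bar u$ are bounded in $H^{N-1}$. We have $u'(t_0-)=v+\cP\dvg R$, and $u'=\bar u$ on the last piece. There is no jump at the start of the waiting interval.
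\item[(b)] At the start of each new window, $u'$ makes an admissible jump at scale $\ell'$ with $\Pi'_q\le\max\{\Pi_q,1\}$ for $q\in\{\gamma,1\}$.
\item[(c)] In the original variables, for $i=0,1,2$ and $1\le p\le\infty$,
\begin{equation}\label{eq:incr}
\|u'-\bar u\|_{W^{i,p}}+\|\cP\dvg R\|_{W^{i,p}}\le\ell^{3/p-1-i-C\eps}(1+n_1)^{1/p}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:smooth}]
We treat two cases together: the \emph{rough} case $u_0\in L^2$ and the \emph{smooth} case $u_0\in H^{N-1}$. After splitting $\Omega$ into countably many $\mathcal F_0$-measurable sets, we may assume that the corresponding norm of $u_0$ is bounded.

\emph{Step 1: the first approximation.} Fix a smooth, mean-free, divergence-free field $e\neq0$, and put $f_0=(\partial_t-\Delta-\frac12\sum L_k^2)(te)$. For $\varkappa\in\N$ let $Z$ solve
\[
dZ=\Big(\Delta Z+\frac12\sum_kL_k^2Z+\varkappa f_0\Big)dt-\sum_kL_kZ\,dB^k,\qquad Z(0)=u_0 .
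\]
Then $Z\in C_tL^2\cap L^2_tH^1$. By \eqref{eq:energy} with $\ell=1$ and its time-weighted version, $t^{i/2}\|Z(t)\|_{H^i}$ has bounded moments of all orders for $t\le1$. In the smooth case so does $\|Z(t)\|_{H^{N-1}}$.

Let $\ell_0\in2^{-\N}$ be small, depending on $\varkappa$ and on the bound for $u_0$. In the smooth case, cut $[0,1)$ into windows of scale $\ell_0$. In the rough case, cut each $[2^{-k-1},2^{-k})$, $k\ge0$, into windows of scale $2^{-k}\ell_0$. These are the windows of generation $0$. On each of them let $u^{(0)}$ be the regular solution that starts from the value of $Z$ at the left end.

Consider such a window at its scale $\ell$. At its left end $\|Z\|_{N-1,\infty}\la\ell^{1/4}$ and $\|Z\|^2_{N-1,2}\la\ell^{-1}$; in the rough case this follows from $t\ge\ell$ and interpolation. In this step probabilities are unconditional. The first bound in \eqref{eq:linest} gives
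\[
\sup_t\|Z\|_{N-1,\infty}\la\ell^{1/4},\qquad\sum_j\sup_t|Z|^2_{N-1,j}\la\ell^{-1}.
\]
In the original variables $Z$ solves \eqref{eq:NS} with the forcing $\cP\dvg(Z\otimes Z+\varkappa\mathcal Rf_0)$. By \eqref{eq:diff} and Lemma \ref{lem:lin},
\[
u^{(0)}-Z=\cP\dvg R,\qquad\|R\|_{N,\infty}\la\ell^{1/2},\qquad\|R\|_{N,1}\la\ell^{-1}.
\]
Neighbouring windows have comparable scales. So, outside an event of probability $\ell^{10}$ per window, the jumps of $u^{(0)}$ are admissible with $\Pi_1\le1$ and $\Pi_\gamma\le\ell^{-3}$, and $u^{(0)}-Z$ obeys \eqref{eq:incr} with $n_1=\ell^{-1}$. We regard $[0,1)$ as the parent of these windows, and say that it \emph{fails} at the first time when one of these properties is violated.

\emph{Step 2: iteration.} Apply Proposition \ref{prop:it} to each jump made before the failure of its parent, and repeat. The windows form a deterministic tree. A window \emph{fails} at its time $\mathfrak f$, if this does not exceed its right end. Windows of one generation are disjoint, and scales are at least halved from one generation to the next. Hence the failure probabilities have sum $O(\ell_0^8)$, and almost surely there are finitely many failures.

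To each failure attach the first time, at or after it, that is not interior to a child of the failing window. Let $\mathfrak t$ be the minimum of these times and of $1$. This is a stopping time, $\mathbb P(\mathfrak t=1)\ge1/2$, and $\mathfrak t>0$ almost surely in the rough case. By induction on the generation, every window that starts before $\mathfrak t$ carries an admissible jump. No window that ends before $\mathfrak t$ has failed.

For $t<\mathfrak t$ define $u^{(n)}(t)$ as follows. If $t$ lies in a window of generation $n$, take $\bar u(t)$ for that window. Otherwise $t$ lies in the waiting interval of a window of lower generation, and we take $u'(t)$ for that window. We stop $u^{(n)}$ at the first failure of generation $\ge n$; almost surely this stopping is void for large $n$. By (a), $u^{(n)}$ solves \eqref{eq:NS} apart from the jumps of generation $n$. For large $n$, the difference $u^{(n+1)}-u^{(n)}$ is bounded by \eqref{eq:incr}.

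\emph{Step 3: convergence.} Consider a window of scale $\ell$ whose ancestor of generation $0$ has scale $\ell_1$. By (b),
\begin{equation}\label{eq:count}
1+n_1\lesssim\min\{\ell^{-1-10\eps},\ \ell_1^{-3}\ell^{-\kappa}\}.
\end{equation}
Let $(1+s)p\le\alpha$, so that $s<2$ and $p<3$. By interpolation in \eqref{eq:incr}, both the increment and the jump belonging to this window have $W^{s,p}$ norm
\[
\lesssim\ell_1^{-3}\ell^{(3-\kappa)/p-1-s-C\eps}\le\ell_1^{-3}\ell^{(3-\kappa-\alpha)/3-C\eps}.
\]
The last exponent is positive. Therefore $u^{(n)}$ converges in $W^{s,p}$ to an adapted continuous process $u$. The convergence is uniform on $[0,\mathfrak t)$ in the smooth case, and on $[t',\mathfrak t)$ for each $t'>0$ in the rough case. In particular it is uniform in $L^2$.

A jump has $\|R\|_{L^1(\T^3)}\lesssim\ell^3n_1\lesssim\ell^2\cdot\ell_1^{-3}\ell^{1-\kappa}$, and the numbers $\ell^2$ in one generation sum to at most $1$. So the total contribution of the jumps to the equation for $u^{(n)}$ tends to zero on these intervals. The drift converges almost surely and the stochastic integrals converge in probability. Hence $u$ solves \eqref{eq:NS} there.

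The time $\mathfrak t$, if positive, either is the right end of a window or lies in the closure of a waiting interval and to the right of its start. In both cases $u^{(n)}(\mathfrak t-)$ is independent of $n$ for large $n$, by (a). Thus $u$ extends continuously to $\mathfrak t$, and $u(\mathfrak t)\in H^{N-1}$.

\emph{Step 4: the initial time in the rough case.} Almost surely there is no failure near $t=0$, and there $\ell_1\simeq\ell_0t$. The $L^2$ and $W^{1,1}$ norms in \eqref{eq:incr} are at most $\ell^{-C\eps}(\ell(1+n_1))^{1/2}$ and $\ell^{-C\eps}\ell(1+n_1)$. Take a geometric mean of the two bounds in \eqref{eq:count}, with weight a large multiple of $\eps$ on the second. Both norms are then $\lesssim\ell^\eps\ell_1^{-C\eps}$. The first bound in \eqref{eq:count} shows that the $L^{6/5}$ norm is $\lesssim\ell^{1/2}$. Summing over generations, for small $t$,
\[
\|u-Z\|_{L^2}+\|u-Z\|_{W^{1,1}}\lesssim t^{-C\eps},\qquad\|u-Z\|_{H^{-1}}\lesssim\|u-Z\|_{L^{6/5}}\lesssim t^{1/2}.
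\]
For small $\eps$ this gives the regularity claimed at $t=0$, and $u(0)=u_0$. Letting $t'\to0$, we obtain the equation on $[0,\mathfrak t]$.

\emph{Step 5: global existence and non-uniqueness.} Restart at $\mathfrak t$ with the smooth case and the shifted Brownian motions, and repeat. Given the past, each round lasts one unit of time with probability at least $1/2$. So the rounds cover $[0,\infty)$ almost surely, and we obtain a global solution $u^\varkappa$ with the required regularity.

In the first round choose $\ell_0$ so small that there is no failure with probability at least $1-1/(\varkappa+1)$. On that event $\|u^\varkappa(1)-Z(1)\|_{L^1}\le1$. Write $Z=Z^0+\varkappa Z^1$ with $Z^0,Z^1$ independent of $\varkappa$. Taking expectations in the equation for $Z^1$ gives $\mathbb EZ^1(1)=e$. Hence $(Z^1(1),e)\ne0$ with positive probability, and the laws of $(u^\varkappa(1),e)$, $\varkappa\in\N$, are not tight. Infinitely many of them are therefore distinct.
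\end{proof}

It remains to prove Proposition \ref{prop:it}. We work at scale $\ell$, so the window is $[0,1)$. By Lemma \ref{lem:lin}, $\|\bar u\|_{N-1,\infty}\la\ell^\delta$.

\subsection{Perturbation of the velocity}
Let $\tilde R$ be the mollification of $R$ at length $\eta$, with a kernel supported in the ball of radius $\eta$. Using the supremum distance, put
\[
m_j=\max_{|i-j|\le2}|R|_{N,i},\qquad\bar m_j=\max_{|i-j|\le5}m_i .
\]
Call $j$ \emph{heavy} if $m_j>m_*$, and \emph{light} otherwise. The number of heavy indices is $n_H\lesssim m_*^{-1}n_q$, for $q\in\{\gamma,1\}$.

By \cite[Lemma 2.4]{DaSz} there are a finite set $\Lambda$ of unit vectors and smooth functions $\Gamma_\xi$ such that $S=\sum_{\xi\in\Lambda}\Gamma_\xi(S)^2\xi\otimes\xi$ for all symmetric $S$ with $|S-\mathrm{Id}|\le1/2$. Put
\[
t_1=(2\cdot8^3|\Lambda|+1)h,\qquad t_2=t_1+\eta^4 .
\]
We cut $[0,t_1)$ into windows of length $\lambda^2$, and $[t_1,t_2)$ into windows of length $\mu^2$. The waiting interval is $[t_2,1-\beta^2)$, and the last window is $[1-\beta^2,1)$.

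\subsubsection{Heavy indices}
An \emph{event} is a pair $\mathsf e=(j,\xi)$ with $j$ heavy and $\xi\in\Lambda$. For a large constant $C_0$, its amplitude is
\[
a_{\mathsf e}=(C_0\ell^\delta)^{1/2}\chi_j\Gamma_\xi\Big(\mathrm{Id}+\frac{\tilde R}{C_0\ell^\delta}\Big),\qquad\text{so that}\quad\sum_\xi a_{\mathsf e}^2\,\xi\otimes\xi=\chi_j^2(\tilde R+C_0\ell^\delta\mathrm{Id}).
\]
We have $|\nabla^ia_{\mathsf e}|\lesssim\nu_i$ and $\|a_{\mathsf e}^2\|_{H^N}+\eta\|a_{\mathsf e}^2\|_{H^{N+1}}\lesssim\ell^\delta$.

To each pair $(j\bmod8,\xi)$ assign its own time slot of length $2h$ in $[0,t_1-h]$. The first half of a slot contains $h\lambda^{-2}$ starting points of windows. Distribute the events of the slot evenly among them. This defines starting times $t_{\mathsf e}$, each shared by at most $n_H\lambda^2h^{-1}+1$ events.

An event follows the local translation by the noise,
\[
X_{\mathsf e}(t)=\sum_k\sigma_k(j)\big(B^k_t-B^k_{t_{\mathsf e}}\big),\qquad|X_{\mathsf e}|\la h^{1/2}\quad\text{on }[t_{\mathsf e},t_{\mathsf e}+h].
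\]
Given a process $u_c$, let $b$ be its mollification at length $\nu$, using a kernel whose moments of orders $1,\dots,N$ vanish. While $\|u_c\|_{N-1,\infty}\le1$ we have $|\nabla^ib|\lesssim\nu_i$. Apply Lemma \ref{lem:tube}, centred at $j$, with amplitude $a_{\mathsf e}$ and background $b(t_{\mathsf e}+t,x+X_{\mathsf e}(t_{\mathsf e}+t))$. Evaluate the resulting fields at $(t-t_{\mathsf e},x-X_{\mathsf e}(t))$, and extend them by zero to $t<t_{\mathsf e}$. Call them $\Sigma_{\mathsf e},w_{\mathsf e},M_{\mathsf e},Q_{\mathsf e}$. Different events have disjoint supports in space-time, up to negligible tails of $w_{\mathsf e}$.

\subsubsection{Light indices}
Let $\Phi=(\eta/\mu)^3\sum_{k\in\Z^3}\phi((\cdot-\eta k)/\mu)$, where $\phi$ is a smooth bump of integral $1$. The mean of $\Phi$ is $1$ and its Fourier coefficients are bounded. So $\Phi-1$ is the Laplacian of a function whose local $L^2$ norms are $O(\eta^2)$. Consequently
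\begin{equation}\label{eq:comb}
\|\chi_j^2\tilde R(\Phi-1)\|_{H^{-2}}\lesssim\eta^2m_j .
\end{equation}
List the light indices by decreasing $m_j$, and deal them cyclically to the $\eta^4\mu^{-2}$ starting points of the windows in $[t_1,t_2)$. This defines times $s_j$ such that, for every $t$ and for both values of $q$,
\begin{equation}\label{eq:deal}
\sum_{s_j=t}m_j^q\lesssim\eta^{-4}\mu^2n_q+m_*^q .
\end{equation}

\subsubsection{The new process}
Let $u_c$ start from $v+\cP\dvg R$ and solve \eqref{eq:NS} with the additional drift $-\cP\dvg\sum_{\mathsf e}M_{\mathsf e}$ and with the increments $-\cP\dvg(\chi_j^2\tilde R\Phi)$ at the times $s_j$. The drift depends on $u_c$ through $b$. By Lemma \ref{lem:tube}(iv) it is non-anticipating and Lipschitz on bounded sets, so $u_c$ is well defined and adapted. Put
\[
u_a=u_c+\sum_{\mathsf e}w_{\mathsf e}.
\]
On each window in $[0,t_1)$, let $u'$ be the regular solution that starts from the value of $u_a$ at the left end. On $[t_1,1-\beta^2)$ let $u'=u_c$, and on the last window let $u'=\bar u$. Since no event is active on $[t_1-h,t_1)$, we have $u'=u_c$ there too. This gives the structure described in (a).

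\subsection{Estimates on the coarse velocity}
Define
\[
J(t)=\tilde R-\sum_{\mathsf e}\int_0^tM_{\mathsf e}\,dt'+\mathbf 1_{t\ge t_1}\sum_{j\text{ heavy}}C_0\ell^\delta\chi_j^2\,\mathrm{Id}-\sum_{j\text{ light}}\mathbf 1_{t\ge s_j}\chi_j^2\tilde R\Phi .
\]
The isotropic term is annihilated by $\cP\dvg$. By \eqref{eq:diff}, $u_c-\bar u=\cP\dvg(J+Y)$ on $[0,t_2]$, where $Y$ solves \eqref{eq:lin} with
\[
Y(0)=R-\tilde R,\qquad F=(\mathcal L+\cA)J,\qquad G_k=\cN_kJ .
\]
By \eqref{eq:kernel}, $|F|_{s-1,i}+|G_k|_{s,i}\lesssim\sum_jK_{ij}|J|_{s+1,j}$ for $-3\le s\le N$.

Near a heavy index we have $\bar m_j>m_*$. For a light index we have $m_j\|\Phi\|_{C^{N+1}}\lesssim m_j\mu^{-N-4}\le\mu^6$. With Lemma \ref{lem:tube}(i) this gives
\begin{equation}\label{eq:Jhigh}
|J(t)|_{N,j}+\eta|J(t)|_{N+1,j}\la\min\{\ell^\delta,\ m_*^{-1}\bar m_j\},\qquad t\le t_2 .
\end{equation}
Moreover $\int M_{\mathsf e}\,dt$ differs from $a_{\mathsf e}^2\xi\otimes\xi$ by $\la h^{1/2}$ in $L^2$, because of (i) and the bound on $X_{\mathsf e}$. So at time $t_1$ the heavy part of $\tilde R$ has been cancelled, up to an error $\la h^{1/2}m_*^{-1}\bar m_j\le\eta\bar m_j$. With \eqref{eq:comb} we obtain
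\begin{equation}\label{eq:Jlow}
|J(t)|_{-2,j}\la\bar m_j\quad(t_1\le t\le t_2),\qquad|J(t_2)|_{-2,j}\la\eta\bar m_j .
\end{equation}

Apply Lemma \ref{lem:lin} with $s=N$. By \eqref{eq:Jhigh} and $t_2^{1/2}\lesssim\eta^2$, the stress $R_c=J+Y$ satisfies
\begin{equation}\label{eq:Rc}
\|R_c\|_{N,\infty}\la\ell^\delta,\qquad\|R_c\|_{N,1}\la m_*^{-1}n_1+1
\end{equation}
on $[0,t_2]$. In particular $\|u_c\|_{N-1,\infty}\la\ell^\delta$.

Now apply the lemma with $s=-3$. We have $|R-\tilde R|_{-3,j}\lesssim\eta\bar m_j$. We use \eqref{eq:Jhigh} on $[0,t_1]$, which has length $O(h)$, and \eqref{eq:Jlow} on $[t_1,t_2]$. For $q\in\{\gamma,1,\infty\}$ this gives
\[
\|R_c(t_2)\|_{-3,q}\la(\eta+h^{1/2}m_*^{-1}+\eta^2)\|R\|_{N,q}+\ell^{90}.
\]
After $t_2$ we continue $R_c$ as the solution of \eqref{eq:diff} without forcing. Then \eqref{eq:Rc} persists, and the last part of Lemma \ref{lem:lin} yields
\begin{equation}\label{eq:gain}
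\|R_c(1-\beta^2)\|_{N,q}\la\eta\|R\|_{N,q}+\ell^{90}.
\end{equation}

\subsection{The new jumps}
There are three kinds of jumps, and each is measured at its own scale. Throughout, $q\in\{\gamma,1\}$.

\subsubsection{The last window}
Here $v'=\bar u(1-\beta^2)$ and $R'=R_c(1-\beta^2)$. At scale $\beta\ell$ we have $\|v'\|_{N-1,\infty}\lesssim\beta$, and $\|R'\|_{N,\infty}\la\eta$ by \eqref{eq:gain}. So the jump is admissible. Each old cube meets $O(\beta^{-3})$ new ones, and $\beta^{-3}\eta^q$ is a positive power of $\ell$. Hence
\begin{equation}\label{eq:n1}
n_q'\le n_q+1 .
\end{equation}

\subsubsection{Windows of scale $\mu\ell$}
At a starting time $t$ we have $v'=u_c(t)$ and $R'=\sum_{s_j=t}\chi_j^2\tilde R\Phi$. At the new scale $\|v'\|_{N-1,\infty}\lesssim\mu$. The term with index $j$ occupies $O(\eta^{-3})$ new cubes, and on each of them its norm is $\lesssim\mu^{-3}m_j\le\mu^N$. So the jump is admissible, and \eqref{eq:deal} gives
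\begin{equation}\label{eq:n2}
n_q'\le\eta^{-8}\big(\mu^{2-3q}n_q+1\big).
\end{equation}

\subsubsection{Windows of scale $\lambda\ell$}
At this scale $\|u_a\|_{N-1,\infty}\la h$, by Lemma \ref{lem:tube}(iii). This gives the first condition in \eqref{eq:adm}.

Put $\cN_{k,\mathsf e}=\sigma_k(j)\cdot\nabla$ for $\mathsf e=(j,\xi)$. By It\^o's formula, the translation by $X_{\mathsf e}$ contributes
\[
\tfrac12\sum_k\cN_{k,\mathsf e}^2w_{\mathsf e}\,dt-\sum_k\cN_{k,\mathsf e}w_{\mathsf e}\,dB^k
\]
to $dw_{\mathsf e}$. In the equation for $u_a$, the term $M_{\mathsf e}$ in \eqref{eq:tube} cancels the additional drift of $u_c$. So, inside each window, $u_a$ solves \eqref{eq:NS} with the forcing $\cP\dvg F\,dt-\sum\cP\dvg G_k\,dB^k$, where
\begin{align*}
F&=\sum_{\mathsf e}\Big(Q_{\mathsf e}+2(u_c-b)\odot w_{\mathsf e}+\frac12\sum_k(\cN_{k,\mathsf e}^2-\cN_k^2)\Sigma_{\mathsf e}\Big)+F_0,\\
G_k&=\sum_{\mathsf e}(\cN_{k,\mathsf e}-\cN_k)\Sigma_{\mathsf e}.
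\end{align*}
The stress $F_0$ comes from applying $\mathcal R$ to the negligible errors, including the products of different events. Its local norms at the new scale are at most $\ell^{150}$.

By \eqref{eq:diff}, $u_a-u'=\cP\dvg Y'$ on each window, where $Y'$ starts from zero and is estimated by Lemma \ref{lem:lin} with $s=N$ at scale $\lambda\ell$. The stress $R'$ of the next jump is minus the sum of the final value of $Y'$ and of the stresses $Q_0$ of the events that start at that time. A negligible error is again absorbed with $\mathcal R$. We estimate the contributions in turn, at the new scale.

\emph{Mollification error.} At scale $\ell$, the derivatives of $u_c-b$ of order $i\le N/2$ are $O(\nu^{N/2-3})$. Those of order $N/2<i\le N-1$ are bounded in local $L^2$, and gain a factor $\lambda^{i-3/2}$ on rescaling. Since $\nu^{N/2-3}\le\ell^{200}$, the term $(u_c-b)\odot w_{\mathsf e}$ lies below the floor in Lemma \ref{lem:lin}.

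\emph{Noise error.} The stress $\Sigma_{\mathsf e}$ is supported in $O(\lambda^{-3})$ new cubes, where its local norms are $\la\lambda^{-1}$. On this support $\sigma_k-\sigma_k(j)$ is $O(\ell)$, together with its derivatives. Write
\[
\cN_k^2-\cN_{k,\mathsf e}^2=\cN_k(\cN_k-\cN_{k,\mathsf e})+(\cN_k-\cN_{k,\mathsf e})\cN_{k,\mathsf e}
\]
and use \eqref{eq:kernel}. The local norms of the noise terms in $F$ and $G_k$ are then $\la\ell^c\lambda^{-1}$ times $K$ applied to the indicator of the supports. They contribute $\la\ell^c\lambda^{-1}\le h$ to $\|R'\|_{N,\infty}$, and $\la\ell^{cq}\lambda^{-4}n_H\le n_q$ to $n_q'$. Here we used that $\eps$ is small compared with $c$.

\emph{Tube error.} During one window $X_{\mathsf e}$ varies by $\la\lambda\ll hr$ in the units of scale $\ell$. By Lemma \ref{lem:tube}(ii), each of $Q_0$ and $Q_{\mathsf e}$ therefore occupies $O(r^2\lambda^{-3})=O(h^{-3}\lambda^{-2})$ new cubes in that window. The local norms of $Q_0$ are $\la h$. In the $i$-th window after $t_{\mathsf e}$, those of the rescaled forcing $\lambda^2Q_{\mathsf e}$ are $\la(i+h^{-2})^{-1}$, and they vanish for $i>h^2r^2\lambda^{-2}=(h\lambda)^{-1}$. Hence $\|R'\|_{N,\infty}\la h$, and the jump is admissible.

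Summed over all windows, one event contributes to the costs at most
\[
\la h^{-3}\lambda^{-2}\sum_{i\le(h\lambda)^{-1}}(1+i)^{-q}\la h^{-4}\lambda^{q-3}.
\]
In a given window, at most $n_H\lambda^2h^{-1}+1$ events have any given age $i$. Since $q\le1$, the $q$-th powers are subadditive, and we conclude that
\begin{equation}\label{eq:n3}
n_q'\le h^{-6}\lambda^{q-1}n_q+\lambda^{-4}.
\end{equation}
The same bounds hold for $Y'$ at all times in its window.

\subsection{Conclusion of the proof}
Multiply \eqref{eq:n1}, \eqref{eq:n2} and \eqref{eq:n3} by the respective $(\ell')^{\kappa_q}$. The coefficients of $\Pi_q$ are
\[
\beta^{\kappa_q},\qquad\eta^{-8}\mu^{\kappa_q+2-3q},\qquad h^{-6}\lambda^{\kappa_q+q-1}.
\]
We have $\kappa_q+2-3q\ge10\eps$ and $\eta\simeq\mu^\eps$. We also have $\kappa_q+q-1\ge4\gamma-3>0$ and $h\gtrsim\lambda^\eps$. So all three coefficients are below $1/2$ for small $\ell$. The additive terms are at most $\lambda^{-4}\ell^\kappa\le1/2$. This proves (b).

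On $[0,t_1)$ we have
\[
u'-\bar u=\cP\dvg R_c+\sum_{\mathsf e}w_{\mathsf e}-\cP\dvg Y' .
\]
On $[t_1,1-\beta^2)$ only the first term is present, and afterwards the difference vanishes. By \eqref{eq:Rc}, Lemma \ref{lem:tube}(iii) and \eqref{eq:n3}, the derivatives of order at most $2$ of $u'-\bar u$ at scale $\ell$ are bounded by $\lambda^{-C}$ in $L^\infty$ and by $\lambda^{-C}(1+n_1)$ in $L^1$. The same is true of $\cP\dvg R$, by \eqref{eq:kernel}. Interpolating and undoing the rescaling gives (c).

Finally, fix a sufficiently small $\varsigma>0$. Let $\mathfrak f$ be the first time at which one of the inequalities used above fails, with $\la$ read as a loss of $\ell^{-\varsigma}$ to a bounded power. All the quantities involved are adapted, so $\mathfrak f$ is a stopping time. There are at most $\ell^{-1}$ new windows. Hence $\mathbb P(\mathfrak f\le t_0+\ell^2\mid\mathcal F_{t_0})\le\ell^{10}$ for small $\ell$, uniformly over admissible jumps. This proves Proposition \ref{prop:it}. \qed

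\end{document}
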